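# Murphy's law without smooth factors, and simply connected rigid surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every scheme of finite type over $\overline{\mathbb Q}$ is Zariski locally isomorphic to an open subscheme of the moduli space of surfaces of general type. The surfaces can be taken smooth and simply connected, with ample canonical bundle. This answers a question of Vakil in characteristic zero. In particular, there exist simply connected, infinitesimally rigid surfaces of general type.

## 1. Introduction

We work over $\overline{\mathbb Q}\subset\mathbb C$. Let $\mathfrak M$ be Gieseker's coarse moduli space of surfaces of general type.

### Previous results

Vakil [V] proved that every singularity of finite type over $\mathbb Z$ appears on a moduli space of surfaces, *up to smooth factors*. He asked [V, §2]: "Can the extra dimensions allowed in the definition of type be excised, i.e. can 'smooth' be replaced by 'étale'?" His covers are branched over general very ample curves, which always bring extra parameters.

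Even the zero-dimensional case is difficult. Bauer and Pignatelli [BP] found the first compact complex manifolds whose Kuranishi space is a non-reduced point, solving a problem of Morrow and Kodaira. Böhning, Graf von Bothmer and Pignatelli [BBP] then realized the one scheme $\operatorname{Spec}\mathbb C[x]/(x^2)$ by a surface with ample canonical bundle, using a computer search. Kapovich and Millson [KM] have a universality theorem for arrangements without smooth factors. As [BBP] explains, it allows lines to coincide and so does not produce such surfaces.

Bauer and Catanese [BC, Question 1.5A] asked for an infinitesimally rigid surface of general type that is not a $K(\pi,1)$. Frapporti and Gleissner [FG] gave such manifolds in each dimension at least 3. Lists of rigid surfaces appear in [BC, SU]. I know of no earlier rigid surface of general type that has been shown to be simply connected.

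### New results

**Theorem.** Let $Z$ be a scheme of finite type over $\overline{\mathbb Q}$ and $z\in Z$ a closed point. There are a Zariski neighbourhood $U$ of $z$ and a smooth projective family $\mathcal X\to U$ of simply connected surfaces with ample canonical bundle such that:

1. at every closed point of $U$, the family is the universal deformation of its fibre;
2. the classifying map $U\to\mathfrak M$ is an open immersion.

**Corollary.**

(a) There are simply connected smooth projective surfaces $X$ with $K_X$ ample and $H^1(X,T_X)=0$.

(b) The spectrum of every finite local $\overline{\mathbb Q}$-algebra is a connected component of $\mathfrak M$.

(c) Every irreducible variety over $\overline{\mathbb Q}$ is birational to an irreducible component of $\mathfrak M$.

(d) For every $\gamma\ne1$ in $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ there is a surface $X$ such that $X$ and $X^\gamma$ both satisfy (a) and are not isomorphic.

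Faithfulness of the Galois action on irreducible components of $\mathfrak M$ is due to Easton and Vakil [EaV]. On connected components it is due to Bauer, Catanese and Grunewald [BCG], who use surfaces with infinite fundamental group.

Vakil's theorem also covers mixed characteristic and gives very ample canonical bundles. I do not claim those two refinements.

### Method

We use standard abelian covers in the form given by Alexeev and Pardini [AP, §1.2], following [P]. Such a cover is defined by its building data alone, with no smoothness or normality assumption, and is studied one eigensheaf at a time. We build one $(\mathbb Z/\ell)^2$-cover over a family of rational surfaces whose total space is as singular as $U$. Three further ingredients are needed.

* Roots of unity freeze all auxiliary parameters of a line arrangement. Reduction modulo a prime shows that this creates no unwanted incidences.
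* The frozen lines make every nontrivial eigensheaf positive enough to exclude non-equivariant deformations.
* Certain exceptional curves are left out of the branch locus. They kill the fundamental group.

## 2. The arrangement

A *node* of a line arrangement lies on exactly two lines, and a *multiple point* on at least three. A deformation of an arrangement is required to keep the lines through each multiple point concurrent.

### 2.1. Equations as gates

We may assume that $Z$ is affine. It descends to a number field. Regard this model as a $\mathbb Q$-scheme and extend scalars to $\overline{\mathbb Q}$. The result contains $Z$ as an open subscheme. So we may assume
$$Z=\operatorname{Spec}O,\qquad O=\overline{\mathbb Q}[\xi_1,\dots,\xi_r]/(f_1,\dots,f_q),\qquad f_j\in\mathbb Z[\xi].$$
After an integer translation, the coordinates of $z$ are distinct and nonzero. Put $\eta_i=\xi_i+t\in O[t]$. The next lemma is a variant of a usual step in proofs of Mnëv's theorem; compare [LV].

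**Lemma 1.** There are a finite set $S\subset O[t]$ containing $0,1,t,\eta_1,\dots,\eta_r$, and a finite list of identities $a+b=c$ and $ab=c$ in $S$, called *gates*, with these properties.

1. Evaluation at $z$ is an injection $S\to\overline{\mathbb Q}[t]$.
2. In every gate $a,b\neq0$, and in multiplication gates $a,b\ne1$. Every element of $S\setminus\{0,1\}$ occurs in a gate.
3. For a $\overline{\mathbb Q}$-algebra $A$, the maps $S\to A$ that fix $0,1$ and respect the gates are exactly the restrictions of $\overline{\mathbb Q}$-algebra maps $O[t]\to A$.

*Proof.* Write $f_j(\eta_1-t,\dots,\eta_r-t)=f_j^+-f_j^-$, where $f_j^\pm$ are sums of monomials in $t,\eta$, with repetitions allowed. Let $d\ge2$ bound their degrees, and put $e_j=d+2j-1$.

Let $S$ consist of $0$, all monomials of degree at most $d$, the powers $t^e$ with $e\le d+2q$, and the partial sums of
$$t^{e_j}+f_j^++t^{e_j+1}\qquad\text{and}\qquad t^{e_j+1}+f_j^-+t^{e_j},$$
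adding one monomial at a time from the left. The two total sums are the same element of $O[t]$. The gates are these additions, together with one factorization into two nonconstant monomials of each monomial in $S$ of degree at least 2. Then (2) and (3) hold.

At $z$, the monomials become distinct monic polynomials, by unique factorization. The proper partial sums of the first expression have degree $e_j$. All partial sums of the second have degree $e_j+1$. Two partial sums of one expression differ by a nonempty sum of monic polynomials, which is nonzero. This proves (1). ∎

We realize gates by von Staudt's complete quadrangles in an affine plane. The table gives their vertices and the slopes of their six sides.

| gate | $w_1,w_2,w_3,w_4$ | $w_1w_2$ | $w_2w_3$ | $w_1w_3$ | $w_1w_4$ | $w_2w_4$ | $w_3w_4$ |
|---|---|---|---|---|---|---|---|
| $a+b$ | $(0,0),(1,0),(1,a),(0,-b)$ | $0$ | $\infty$ | $a$ | $\infty$ | $b$ | $a+b$ |
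| $ab$ | $(-1,0),(-b,0),(0,b),(0,ab)$ | $0$ | $1$ | $b$ | $ab$ | $a$ | $\infty$ |

No three vertices are collinear if $a,b\ne0$, and also $a,b\neq1$ in the second row.

The slopes determine the triangle $w_1w_2w_3$ up to a *dilatation* $w\mapsto\lambda w+w_0$. Two further slopes then determine $w_4$. Thus the five input slopes force the remaining one to be $a+b$, respectively $ab$. This remains true over a local ring, for quadrangles that are nondegenerate over the residue field.

### 2.2. An arrangement with free parameters

Build an arrangement $\mathcal B$ in $\mathbb P^2$ in four steps.

**Step 1.** Take five general lines $\Lambda,\Lambda_0,\Lambda_1,\Lambda_\infty,\Lambda_t$. Choose affine coordinates on $\mathbb P^2\setminus\Lambda$ in which $\Lambda_0,\Lambda_1,\Lambda_\infty$ have slopes $0,1,\infty$. They are unique up to dilatation. Call slopes in these coordinates *$\Lambda$-slopes*. The $\Lambda$-slope $\tau$ of $\Lambda_t$ is general, so the numbers $s(z,\tau)$, $s\in S$, are distinct.

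**Step 2.** For each gate, add a general dilatation of its quadrangle, evaluated at $(z,\tau)$. A general translation moves its lines off the earlier affine crossings, and its affine crossings off the earlier lines. So the only multiple points outside $\Lambda$ are the vertices. Lines meet on $\Lambda$ only when they represent the same element of $S\cup\{\infty\}$.

**Step 3.** Add eight general lines $R_1,\dots,R_8$. If necessary, add one more general line so that the number of lines so far is $h-3$ with $h$ even.

Put $j_0=10$. Choose integers $j_1,\dots,j_h$ and define $J$ by
$$j_i>10h^2j_{i-1},\qquad j_i\not\equiv i\pmod 2,\qquad J=2\sum_{i=1}^h(-1)^ij_i-1. \tag{1}$$
Then $J\ge j_h$.

**Step 4.** Add general lines $B_0,B_1,P_0$. For $0\le j<J$, add a general line $P_{j+1}$ through $P_j\cap B_{j\bmod2}$. Call the resulting triple points *chain points*.

Now choose general points on the lines, called *pins*:

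* two on each line that was chosen without constraint;
* one on each side of each triangle $w_1w_2w_3$;
* one on each $P_j$ with $j\ge1$.

Let $\mathbf p=(p_1,\dots,p_\nu)$ be the pins. They determine every choice in Steps 1–4. We can therefore repeat the construction with other pins, and with the values $s(u,\tau)$ for $u\in Z$. This gives a family $\mathcal B(u,\mathbf p')$ over a Zariski neighbourhood of $(z,\mathbf p)$ in the scheme $Z\times(\mathbb P^2)^\nu$.

The construction commutes with projective transformations of the pins. All concurrences of $\mathcal B$ hold identically in the family, because the gates hold in $O[t]$. Shrink the neighbourhood so that there are no others. We will use the following property.

**(★)** Over a local Artinian algebra $A$, a deformation of $\mathcal B(u,\mathbf p')$ in which the lines still pass through their constant pins equals $\mathcal B(u_A,\mathbf p')$ for a unique $u_A\in Z(A)$ lifting $u$.

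Indeed, the lines of Steps 1, 3 and 4 are constant. The lines representing a given $s\in S$ keep a common $\Lambda$-slope. These slopes define a map $S\to A$ that fixes $0,1$, sends $t$ to the constant $\tau$, and respects the gates. Lemma 1(3) gives $u_A$. The slopes and the pins then determine the quadrangles.

### 2.3. General position

Choose new, general affine coordinates $(x,y)$. From now on, *vertical*, *horizontal* and *slope* refer to these. All other affine lines are *oblique*. Let $o_1$ and $o_2$ be the points at infinity of the verticals and of the horizontals. We may assume the following.

**(G1)** The lines $C\in\mathcal B$ are oblique. Their slopes $m_C$ are distinct and different from $\pm1$.

**(G2)** Let $\mathcal B^+$ consist of $\mathcal B$, the vertical and the horizontal through each pin, and the lines $x=0$, $y=0$, $y=x$. These lines are distinct. The only triples meeting at an affine point are the concurrent triples of $\mathcal B$, the three lines at each pin, and the last three lines.

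**(G3)** Let $\mathcal F$ consist of the lines
$$x=0,\quad x=1,\quad x=1/m_{R_i}\ (i>4);\qquad y=0,\quad y=1,\quad y=m_{R_i}\ (i\le4);$$
$$y=x,\qquad x+y=1,\qquad y=m_Cx\ \ (C\in\mathcal B).$$
These lines are distinct. Apart from the origin, the only affine multiple points are the triple points $(1,0)$, $(0,1)$, $(1,1)$, $(1,m_{R_i})$ for $i\le4$, and $(1/m_{R_i},1)$ for $i>4$.

To obtain (G1) and (G2), choose $o_1$, $o_2$, the origin and the scale of $y$ generally, in that order.

For (G3), note that rescaling $y$ multiplies all $m_C$ by a general $\lambda$. Write $c$ for various nonzero constants. The verticals of $\mathcal F$ have $x_0\in\{0,1,c/\lambda\}$, the horizontals have $y_0\in\{0,1,c\lambda\}$, and the obliques through the origin have slope $m\in\{1,c\lambda\}$. A concurrence away from the origin means one of
$$y_0=mx_0\neq0,\qquad x_0+y_0=1,\qquad x_0(1+m)=1,\qquad y_0(1+m)=m.$$
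These hold identically in $\lambda$ only in the listed cases.

Conditions (G1)–(G3) are Zariski open in $\mathbf p$. We may therefore assume that every pin $p_i=(\alpha_i,\beta_i)$ lies in $\mathbb Z^2$.

### 2.4. Freezing the parameters

Let $n$ be a prime, sufficiently large in terms of the data chosen so far. Throughout, $O(1)$ means a bound independent of $n$. Put $\zeta=e^{2\pi i/n}$ and $\varpi=1-\zeta$. Replace the pins by
$$\tilde p_i=(1-\zeta^{\alpha_i},\,1-\zeta^{\beta_i}).$$
For $u$ near $z$, let $\mathcal A_u$ consist of the following lines, where $\omega$ runs over the $n$-th roots of unity.

* **Obliques:** the lines of $\mathcal B(u,\tilde{\mathbf p})$, together with $M_0:y=x$, $M_1:y=\zeta x$ and $M_2:x+y=1$.
* **Verticals:** $x=0$, those through the pins, the lines $x=\omega$, and those through $R_i\cap\{y=\omega\}$ for $i>4$.
* **Horizontals:** $y=0$, those through the pins, the lines $y=\omega$, and those through $R_i\cap\{x=\omega\}$ for $i\le4$.

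Delete at most three verticals and three horizontals of the last kind, so that each pencil has $N$ lines with $4\mid N$. Then $N\ge5n$. The number $k$ of obliques is independent of $n$.

**Lemma 2.** There is a neighbourhood $U$ of $z$ over which $\mathcal A_u$ is defined, its lines are distinct, no two obliques are parallel, and its multiple points are exactly:

(a) $o_1$ and $o_2$;

(b) the multiple points of $\mathcal B(u,\tilde{\mathbf p})$, with no further lines through them;

(c) the origin, which lies on $x=0$, $y=0$, $M_0$ and $M_1$;

(d) the following triple points, each on one vertical, one horizontal and one oblique:

* the pins;
* the points $(\omega,\omega)$ and $(\omega,\zeta\omega)$;
* the points where $M_2$ meets an axis, or a vertical or horizontal through a pin;
* the points of the $R_i$ that define the undeleted lines of the last kind.

All these concurrences hold identically over the scheme $U$.

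*Proof.* The last assertion holds by construction. The others are then open conditions, so we check them at $u=z$.

Fix a valuation of $\overline{\mathbb Q}$ over $n$ and reduce modulo its maximal ideal. Then
$$\omega\equiv1,\qquad\varpi\equiv0,\qquad \tilde p_i/\varpi\equiv p_i.$$
Conditions (G1)–(G3), and the nondegeneracy of the construction, say that finitely many fixed algebraic numbers are nonzero. So they survive reduction for large $n$.

By equivariance, $\mathcal B(z,\tilde{\mathbf p})$ is $\mathcal B(z,\tilde{\mathbf p}/\varpi)$ scaled by $\varpi$, and the latter has the same reduction as $\mathcal B(z,\mathbf p)$. Hence the lines of $\mathcal A_z$ reduce to the lines of $\mathcal F$. Lines with the same reduction are distinct by their definitions. The obliques have distinct reduced slopes, except for $M_0$ and $M_1$, whose slopes are $1\neq\zeta$.

Suppose three lines meet at an affine point. At most one is vertical and at most one is horizontal.

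If $M_0$ and $M_1$ both occur, the point is the origin. No line of $\mathcal B(z,\tilde{\mathbf p})$ passes through it, by (G2). So we are in case (c).

Otherwise the three reductions have distinct directions and meet at an affine multiple point of $\mathcal F$. There are two possibilities.

* This point is the origin. Divide both coordinates by $\varpi$ before reducing. We obtain three distinct concurrent lines of $\mathcal B^+$. By (G2), we are in case (b), in case (c), or at a pin.
* It is one of the triple points in (G3). Then the three lines are a vertical, a horizontal, and one of the $M_i$ or $R_i$. The reduction identifies the kind of each line, and their equations give the remaining points in (d). ∎

**Lemma 3.** For a closed point $u\in U$, the ring $\widehat{\mathcal O}_{U,u}$ pro-represents the deformations of $\mathcal A_u$ modulo projective transformations.

*Proof.* Take a deformation over a local Artinian algebra. A unique projective transformation makes the four multiple points $o_1,o_2,(0,0),(1,1)$ constant. Then both axes, $M_0$, $x=1$ and $y=1$ are constant, and $M_1$ becomes $y=cx$.

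The triple points on $M_0$ and $M_1$ force the lines $x=\zeta^i$ and $y=\zeta^i$ to become $x=c^i$ and $y=c^i$. Hence $c^n=1$. Since $c$ lifts the simple root $\zeta$, we get $c=\zeta$.

The line $M_2$ passes through $(1,0)$ and $(0,1)$, so it is constant. Its triple points make the verticals and horizontals through the pins constant. Thus the pins are constant. So are the $R_i$, and hence the remaining verticals and horizontals. Now apply (★). ∎

## 3. Labels

We give each line $C$ a label $g_C\in\mathbb Z^2$. Put $v_j=(-1)^j(j,1)$ and
$$g_{P_j}=v_j,\qquad g_{B_0}=(1,0),\qquad g_{B_1}=(-1,0).$$
Every other line receives an *index* $j\in[0,J]$ and the label $-v_j$, as follows.

* The $h$ remaining obliques are called *singles*. They receive the indices $j_1,\dots,j_h$, one each.
* The verticals receive the indices $0,1,3,4$, each $N/4$ times.
* The horizontals receive the indices $5,6,8,9$, each $N/4$ times.

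We prescribe the indices of the vertical and the horizontal through certain pins. At a pin of $P_j$ they are $(0,5)$ if $j\notin\{0,5\}$, and $(1,6)$ otherwise. At a pin of $B_0$ or $B_1$ they are $(0,6)$. This is possible for large $n$.

We have
$$v_0+v_1+v_3+v_4=0=v_5+v_6+v_8+v_9. \tag{2}$$
The labels of the $P_j$ sum to $(-(J+1)/2,0)$. By (1), those of the singles sum to $((J+1)/2,0)$. Hence $\sum_C g_C=0$.

A *tie* is a node whose two lines have opposite labels. By Lemma 2, the only multiple points on $P_j$ are chain points and pins. The prescribed indices therefore ensure that $P_j$ meets every line of index $j$ in a tie. The only other tie is $B_0\cap B_1$.

Let $\Sigma$ be the set of multiple points and ties. For $p\in\Sigma$, let $\mu_p$ be the number of lines through $p$, and put $g_p=\sum_{C\ni p}g_C$.

**Lemma 4.** We have $g_p=0$ at $o_1$, $o_2$, the chain points and the ties. At every other $p\in\Sigma$, $\det(g_p,g_C)\ne0$ for all lines $C\ni p$. At a node outside $\Sigma$, the two labels are linearly independent.

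*Proof.* The first assertion follows from (2) and from $v_j+v_{j+1}=-(-1)^j(1,0)$. For the last, proportional labels are equal or opposite, and lines with equal labels meet at $o_1$ or $o_2$. The middle assertion has three cases.

*A pin of $B_0$ or $B_1$.* Here $g_p=(-6\pm1,-2)$. It is not proportional to $(1,0)$, $(0,1)$ or $(6,1)$.

*A pin of $P_j$.* Here $g_p=v_j-v_a-v_b$, where $a,b$ have opposite parity and $j\ne a,b$. The vector $v_a+v_b=\pm(a-b,0)$ is independent of $v_j$. The vector $v_j-v_a$ is either $\pm(j-a,0)$, or $\pm(j+a,2)$ with $j+a$ odd. In both cases it is independent of $v_b$. The same holds with $a$ and $b$ exchanged.

*Any other point.* The lines through $p$ have distinct indices $j_C$ and labels $\epsilon_C(j_C,1)$ with $\epsilon_C=\pm1$. At least one is a single. We have
$$\pm\det(g_p,g_C)=\sum_{C'\ni p}\epsilon_{C'}(j_{C'}-j_C).$$
This is an integer combination of at most $h+2$ indices, with coefficients bounded by $h+1$. If the index of some single has a nonzero coefficient, the sum is nonzero by the growth condition in (1). Otherwise $C$ is the only single through $p$ and its coefficient vanishes. The sum is then, up to sign, the difference of a vertical index and a horizontal index, which is nonzero. ∎

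## 4. The covers

Let $\mathcal Y\to U$ be the blow-up of $\mathbb P^2_U$ along the disjoint sections $\Sigma$. Write $\sigma:Y\to\mathbb P^2$ for a closed fibre, $H$ for the pullback of a line, and $E_p$ for the exceptional curves. We denote a line and its strict transform by the same letter. Give $E_p$ the label $g_p$.

Let $D=\sum D_i$ consist of all the lines and of those $E_p$ with $g_p\ne0$. It has simple normal crossings.

Choose a prime $\ell>J$ that exceeds the absolute values of all the determinants in Lemma 4. One more lower bound on $\ell$ is imposed in §7. The pair $(Y,D)$ does not depend on $\ell$.

Let $G=(\mathbb Z/\ell)^2$. For $\chi\in\operatorname{Hom}(G,\mathbb Z/\ell)$, let $a_\chi(D_i)\in\{0,\dots,\ell-1\}$ represent the value of $\chi$ on the label of $D_i$. Define
$$L_\chi=\Big(\frac1\ell\sum_Ca_\chi(C)\Big)H-\sum_{p\in\Sigma}\Big\lfloor\frac1\ell\sum_{C\ni p}a_\chi(C)\Big\rfloor E_p. \tag{3}$$
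This class is integral because $\sum g_C=0$. It satisfies $\ell L_\chi=\sum a_\chi(D_i)D_i$ in the free group on $H$ and the $E_p$. The fundamental relations follow:
$$L_\chi+L_{\chi'}=L_{\chi+\chi'}+\sum_i\varepsilon^i_{\chi,\chi'}D_i,\qquad \varepsilon^i_{\chi,\chi'}=\Big\lfloor\frac{a_\chi(D_i)+a_{\chi'}(D_i)}\ell\Big\rfloor .$$

The same formulas define line bundles $\mathcal L_\chi$ on $\mathcal Y$. Choose equations $s_i$ for the relative divisors $\mathcal D_i$. Multiplication by $\prod_i s_i^{\varepsilon^i_{\chi,\chi'}}$ makes $\bigoplus_\chi\mathcal L_\chi^{-1}$ a commutative algebra. Associativity is the identity
$$\varepsilon^i_{\chi,\chi'}+\varepsilon^i_{\chi+\chi',\chi''}=\varepsilon^i_{\chi,\chi'+\chi''}+\varepsilon^i_{\chi',\chi''},$$
so it does not matter whether $U$ is reduced. The relative spectrum $\mathcal X\to\mathcal Y$ is the standard cover of [AP, §1.2]. It is flat and projective over $U$.

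By Lemma 4, the labels of two components of $D$ that meet form a basis of $G$. Hence each fibre $\pi:X\to Y$ is a smooth connected surface [P, Prop. 3.1], and $\mathcal X\to U$ is smooth.

Put $F_i=H-E_{o_i}$ and $\Sigma'=\Sigma\setminus\{o_1,o_2\}$. The strict transform of the line at infinity is $C_\infty=H-E_{o_1}-E_{o_2}$.

**Lemma 5.** For large $n$ the following holds. Let
$$Q=a_1F_1+a_2F_2+dH-\sum_{p\in\Sigma'}e_pE_p$$
be a $\mathbb Q$-divisor with $a_1,a_2\ge N/4$, $d\ge0$ and $0\le e_p\le\mu_p-1$. Then $Q\cdot E_p=e_p$ for $p\in\Sigma'$, $Q\cdot C_\infty=d$, and $Q\cdot C>k+1$ for every other irreducible curve $C$. In particular, $Q$ is nef.

*Proof.* The two equalities are immediate, and $Q\cdot E_{o_i}=a_i\ge N/4$. Note that $e_p\le k+1$.

Let $C$ be an oblique of the arrangement. The lines $M_0,M_1,R_i$ contain at most $n$ triple points of type (d) and $O(1)$ further points of $\Sigma'$. Eight of the $P_j$ contain $N/4$ ties and $O(1)$ further points. Every other oblique contains $O(1)$ points of $\Sigma'$. Therefore
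$$Q\cdot C\ge N/2-\max(2n,N/4)-O(1)\ge N/10-O(1).$$

Let $C$ be any remaining curve, and put $\delta=H\cdot C>0$. The $F_i$ are nef, and $(F_1+F_2)\cdot C=(H+C_\infty)\cdot C\ge\delta$. Every point of $\Sigma'$ lies on one of the $k$ obliques, so Bézout's theorem gives $\sum_{p\in\Sigma'}E_p\cdot C\le k\delta$. Hence $Q\cdot C\ge\big(N/4-k(k+1)\big)\delta$. ∎

**Lemma 6.** The divisor $K_X$ is ample, and $L_\chi-4H$ is nef for every $\chi\ne0$.

*Proof.* Put $\theta=1-1/\ell$. By the Hurwitz formula, $K_X=\pi^*Q$ with $Q=K_Y+\theta D$. In the notation of Lemma 5,
$$a_i=\theta N-1,\qquad d=\theta k-1\geq1,\qquad e_p=\theta(\mu_p-\delta_p)-1,$$
where $\delta_p=1$ if $E_p\subset D$ and $\delta_p=0$ otherwise. Since $\mu_p-\delta_p\ge2$, we have $e_p>0$. So $Q$ is positive on every curve. Also $Q-H$ is nef, which gives $Q^2>0$. Thus $Q$ and $K_X$ are ample.

Now write $L_\chi$ in the form of Lemma 5. The four vertical labels sum to zero and generate $G$. So the sum of their four values $a_\chi$ is a positive multiple of $\ell$, and $a_1\ge N/4$. Likewise $a_2\ge N/4$. Formula (3) gives $0\le e_p\le\mu_p-1$.

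Each single and the line $P_j$ tied to it together contribute 1 to $d$, unless $\chi$ kills their labels. This happens for at most one single, because $\ell>J$. So $d\ge h-1\ge4$, and Lemma 5 applies to $L_\chi-4H$. ∎

## 5. Deformations

By [P, Prop. 4.1], the eigensheaves of $\pi_*T_X$ are
$$T_Y(-\log\Delta_\chi)\otimes L_\chi^{-1},\qquad \Delta_\chi=\sum_{a_\chi(D_i)\ne\ell-1}D_i.$$
In particular, the invariant part is $T_Y(-\log D)$.

**Proposition 7.** For $\chi\neq0$, $H^1\big(Y,T_Y(-\log\Delta_\chi)\otimes L_\chi^{-1}\big)=0$.

*Proof.* Write $L=L_\chi$. Call a sheaf $\mathcal G$ on $Y$ *good* if $H^1(\mathcal G\otimes\mathcal O(K_Y+L))=0$. An extension of good sheaves is good. By Serre duality, we must show that $\Omega^1_Y(\log\Delta_\chi)$ is good.

Let $\Delta$ be the sum of the lines in $\Delta_\chi$, and let $E=\sum_{p\in\Sigma}E_p$. In a chart $(x,v)\mapsto(x,xv)$ of the blow-up, both $\sigma^*\Omega^1_{\mathbb P^2}$ and $\Omega^1_Y(\log E)(-E)$ are generated by $dx$ and $x\,dv$. So these sheaves are equal. The residue and restriction sequences [EV, 2.3] give
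$$0\to\sigma^*\Omega^1_{\mathbb P^2}\to\Omega^1_Y(\log(\Delta+E))(-E)\to\bigoplus_{C\subset\Delta}\mathcal O_C(-E)\to0,$$
$$0\to\Omega^1_Y(\log(\Delta+E))(-E)\to\Omega^1_Y(\log\Delta)\to\bigoplus_{p\in\Sigma}\Omega^1_{E_p}(\log\Delta|_{E_p})\to0,$$
$$0\to\Omega^1_Y(\log\Delta)\to\Omega^1_Y(\log\Delta_\chi)\to\bigoplus_{E_p\subset\Delta_\chi}\mathcal O_{E_p}\to0.$$
It suffices to show that $\sigma^*\Omega^1_{\mathbb P^2}$ and the three quotients are good.

Pull back the Koszul sequence $0\to\mathcal O(-3)\to\mathcal O(-2)^{\oplus3}\to\Omega^1_{\mathbb P^2}\to0$. By Lemma 6, $L-2H$ and $L-3H$ are nef and big. Kawamata–Viehweg vanishing gives
$$H^1(K_Y+L-2H)=H^2(K_Y+L-3H)=0.$$
So $\sigma^*\Omega^1_{\mathbb P^2}$ is good.

The quotients are sums of line bundles on smooth rational curves. We need their degrees to be at least $-1$ after twisting. Put $e_p=L\cdot E_p\ge0$ and $b_p=\Delta\cdot E_p$. The three twisted degrees are
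$$(L-3H)\cdot C\ge0,\qquad b_p+e_p-3,\qquad e_p-1\ge-1.$$
It remains to prove $b_p+e_p\ge2$. Exactly $\mu_p-b_p$ lines through $p$ have $a_\chi=\ell-1$.

Suppose $\mu_p\ge3$. If $b_p=0$, then $e_p\ge\lfloor3(\ell-1)/\ell\rfloor=2$. If $b_p=1$, then $e_p\ge\lfloor2(\ell-1)/\ell\rfloor=1$.

Suppose $p$ is a tie. If both values of $a_\chi$ vanish, then $b_p=2$. Otherwise they sum to $\ell$, so $e_p=1$. They cannot both equal $\ell-1$, so $b_p\ge1$. ∎

**Proof of part (1) of the Theorem.** The comparison of deformation functors follows [FP, M, V, BBP]. Let $\operatorname{Def}_{Y,D}$ be the functor of deformations of $Y$ together with each component of $D$. Its tangent space is $H^1(T_Y(-\log D))$.

In an infinitesimal deformation of $Y$, the $(-1)$-curves $E_p$ lift uniquely and can be contracted. So the deformation is a blow-up of the plane along sections, unique up to a projective transformation [V, Prop. 3.2 and its proof].

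Line bundles lift uniquely because $H^1(\mathcal O_Y)=0$. A lift of a line $C$ is therefore given by a linear form vanishing on the sections that lift the points of $\Sigma\cap C$. A tie imposes no condition on the lines. By Lemma 3, $\widehat{\mathcal O}_{U,u}$ pro-represents $\operatorname{Def}_{Y,D}$.

Since $H^0(T_X)=0$, the surface $X=X_u$ has a universal deformation ring $R_X$. By Proposition 7,
$$H^1(T_X)=H^1(T_X)^G=H^1(T_Y(-\log D)). \tag{4}$$
In characteristic zero, a finite group acting trivially on the tangent space of a complete local ring acts trivially on the ring. So $G$ acts trivially on $R_X$, and its action on $X$ extends uniquely to every infinitesimal deformation.

Linearizing the action locally shows that the quotient, with its branch components, is a deformation of $(Y,D)$. Taking quotients and using the family $\mathcal X$ thus give maps
$$\widehat{\mathcal O}_{U,u}\to R_X\to\widehat{\mathcal O}_{U,u}$$
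whose composite is the identity. The first map is injective on cotangent spaces. These have equal dimension by (4), so the first map is surjective. Both maps are therefore isomorphisms. ∎

## 6. The fundamental group

We use a form of the Lefschetz theorem; compare [N, §2].

**Lemma 8.** Let $W$ be an effective, nef and big divisor on a smooth complex projective surface $X$. Then the preimage of its support in the universal cover of $X$ is connected.

*Proof.* The support is connected by the Hodge index theorem. For large $m$, the system $|mW|$ defines a map with two-dimensional image on the complement $X^0$ of its base locus. For a general member $W'$, the curve $W'\cap X^0$ is irreducible and its fundamental group surjects onto $\pi_1(X^0)$ [FL, Thm. 1.1], hence onto $\pi_1(X)$.

We can choose $W'$ inside a neighbourhood that deformation retracts onto $\operatorname{Supp}W$. So $\pi_1(\operatorname{Supp}W)\to\pi_1(X)$ is onto, which proves the claim. ∎

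**Proposition 9.** The surface $X$ is simply connected.

*Proof.* We use connectedness to show that certain inertia groups are normal. This idea goes back to the work of Abhyankar, Fulton and Nori on Zariski's conjecture.

Let $\widetilde X$ be the universal cover of $X$, and let $\Gamma$ be the group of all lifts of elements of $G$. Then $\widetilde X/\Gamma=Y$, and
$$1\to\pi_1(X)\to\Gamma\to G\to1$$
is exact. The group $\Gamma$ is a quotient of the fundamental group of the complement of the arrangement. So it is generated by meridians of lines. Each meridian of $C$ generates the inertia group, of order $\ell$, of a component of the preimage of $C$ in $\widetilde X$. All meridians of $C$ are conjugate.

A small loop around $E_p$ is a product of suitable meridians of the lines through $p$. If $g_p=0$, the cover is unbranched along $E_p$. This gives:

**(†)** At each chain point or tie, a product of meridians, one for each line through the point, is trivial in $\Gamma$.

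At a tie, the local fundamental group of the complement is $\mathbb Z^2$, generated by the two meridians. By (†), its image in $\Gamma$ is generated by either one. Hence all components over the two lines that meet a given component over $E_p$ have the same inertia group.

Fix $j\in\{0,1\}$. Let $V$ run over the $N/4$ verticals of index $j$, and let $E_V$ be the exceptional curve over the tie $P_j\cap V$. Put
$$W=k\Big(P_j+\sum_VE_V\Big)+\sum_V(V+E_V).$$
Besides its ties, $P_j$ contains exactly three points of $\Sigma$. The curves $V$ are disjoint and satisfy $V^2\ge-k$. Therefore
$$W\cdot E_V=0,\qquad W\cdot V=k+1+V^2>0,\qquad W\cdot P_j=N/4-2k>0.$$
So $W$ is nef and big. By Lemma 8 applied to $\pi^*W$, its preimage in $\widetilde X$ is connected.

In this preimage, components meet only over the points $E_V\cap P_j$ and $E_V\cap V$. Hence all components over $P_j$ and over the $V$ have one and the same inertia group $I_j$. In particular, $I_j$ is normal in $\Gamma$.

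Now consider $\Gamma/I_0I_1$. The meridians of $P_0$ and $P_1$ are trivial there. We apply (†) repeatedly. The first chain point kills the meridians of $B_0$, and the tie $B_0\cap B_1$ kills those of $B_1$. The other chain points kill those of $P_2,\dots,P_J$ in turn. Every remaining line is tied to some $P_j$, so its meridians are trivial too.

Thus $\Gamma=I_0I_1$ has order at most $\ell^2=|G|$, and $\pi_1(X)=1$. ∎

## 7. The map to the moduli space

Lemmas 5 and 6 and Proposition 9 use only the labels and the incidences of the arrangement, including those with the line at infinity. So they also hold for Galois conjugates of the $\mathcal A_u$.

We have $K_X^2=\ell^2(K_Y+\theta D)^2\le c\,\ell^2$, with $c$ independent of $\ell$ and $u$. Our last requirement on $\ell$ is $\ell>42^2c$.

**Lemma 10.** Let $\mathcal A,\mathcal A'$ be among the $\mathcal A_u$ and their Galois conjugates, with covers $X,X'$. Every isomorphism $X\to X'$ lies over a projective transformation that takes each $P_j$ and each single of $\mathcal A$ to the corresponding line of $\mathcal A'$.

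*Proof.* Xiao [X] proved that $|\operatorname{Aut}X|\le42^2K_X^2$ for minimal surfaces of general type. Hence $[\operatorname{Aut}X:G]<\ell$. By Sylow's theorem, $G$ is the unique Sylow $\ell$-subgroup of $\operatorname{Aut}X$. The same holds for $X'$. So the isomorphism descends to an isomorphism $(Y,D)\to(Y',D')$.

Apply Lemma 5 to $K_Y+D$. Here $a_i=N-1$, $d=k-1$ and $e_p=\mu_p-\delta_p-1$. The irreducible curves of degree at most $k+1$ are exactly $C_\infty$ and the $E_p$ with $p\in\Sigma'$. The isomorphism preserves this set of curves.

Contracting them gives $\mathbb P^1\times\mathbb P^1$, with coordinates $x,y$. The obliques become the components of bidegree $(1,1)$ of the image of $D$. Their only common point is $(\infty,\infty)$. The induced automorphism of $\mathbb P^1\times\mathbb P^1$ fixes this point, so it is an affine linear map of the $(x,y)$-plane.

This map preserves the arrangement, the set $\Sigma'$, and the condition $E_p\subset D$. By Lemma 4, it preserves chain points and ties.

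The $P_j$ are the lines containing exactly one or two chain points. Joining two of them when they share a chain point gives the path $P_0,\dots,P_J$. The path cannot be reversed, since $P_0$ has $N/4$ ties and $P_J$ has at most one. So each $P_j$ goes to its counterpart. Each single is the only line tied to its $P_j$, so it also goes to its counterpart. ∎

**Proof of part (2) of the Theorem.** Consider an isomorphism $X_u\to X_{u'}$. The lines $P_0,\dots,P_3$ do not depend on $u$, and no three are concurrent. So the transformation in Lemma 10 is the identity.

The singles of $\mathcal A_u$ and $\mathcal A_{u'}$ therefore coincide. Their $\Lambda$-slopes include $\tau$ and all $\xi_i+\tau$, so $u=u'$. The same argument gives $\operatorname{Aut}X_u=G$.

The completed local ring of $\mathfrak M$ at $[X_u]$ is $R_{X_u}^{\operatorname{Aut}X_u}$. By §5, this equals $R_{X_u}=\widehat{\mathcal O}_{U,u}$. So $U\to\mathfrak M$ is étale and injective on closed points. Hence it is an open immersion. Together with Lemma 6 and Proposition 9, this completes the proof of the Theorem. ∎

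**Proof of the Corollary.** For (a), take $Z$ to be a reduced point. For (b), the image of $U=Z$ is an open subscheme supported at one closed point, so it is a connected component. For (c), take the closure of the image of $U$.

For (d), choose $\lambda\in\overline{\mathbb Q}$ with $\gamma(\lambda)\ne\lambda$. Let $Z$ be defined by the minimal polynomial of $\lambda$, and take $z=\lambda$. Then $X=X_z$ is infinitesimally rigid. So is $X^\gamma$, which is the cover attached to $\mathcal A_z^\gamma$ and is therefore simply connected.

If $X\cong X^\gamma$, Lemma 10 shows that $\gamma$ fixes the $\Lambda$-slopes $\tau$ and $\lambda+\tau$, since these are cross-ratios determined by the singles. This contradicts $\gamma(\lambda)\ne\lambda$. ∎
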